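\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{remark}{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\U}{\mathcal U}
\newcommand{\D}{\mathcal D}
\newcommand{\dd}{\mathrm d}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}

\title{Transport noise does not prevent blow-up of smooth solutions of the incompressible porous media equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Lie transport noise fails to prevent singularities in a nonlinear incompressible fluid model, the two-dimensional porous media equation. Take any finite family of real-analytic, divergence-free diffusion vector fields, of any intensity. We construct deterministic $C^\infty$ initial data whose solutions blow up in an arbitrarily short time with probability arbitrarily close to one. We also construct arbitrarily small $C^\infty$ data that blow up with positive probability. There is no force, boundary or symmetry assumption. The singularity comes from a cascade of Rayleigh--Taylor instabilities that selects its own place and time, so the datum can be chosen before the noise is known. The argument is pathwise and uses only H\"older continuity of the noise in time.
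\end{abstract}

\noindent\textbf{Keywords:} transport noise, regularisation by noise, finite-time blow-up, porous media equation, geometric optics.

\section{Introduction}

This work concerns the formation of singularities in the SPDE
\begin{equation}\label{spde}
\begin{aligned}
&\dd\rho+u\cdot\nabla\rho\,\dd t+\sum_{i=1}^N\xi_i\cdot\nabla\rho\circ\dd W^i_t=0,\qquad \rho(0)=\rho_0,\\
&u=\nabla^\perp\psi,\qquad \Delta\psi+\partial_1\rho=0,\qquad x\in\T^2=(\mathbb R/2\pi\mathbb Z)^2,
\end{aligned}
\end{equation}
where
\begin{itemize}
\item $\rho$ is the density of the fluid, and $u$ is its velocity, given by Darcy's law;
\item $\xi_1,\dots,\xi_N$ are prescribed divergence-free vector fields;
\item $W^1,\dots,W^N$ are independent Brownian motions, and the integrals are of Stratonovich type;
\item $\rho_0$ is smooth and does not depend on the noise.
\end{itemize}
Without noise, \eqref{spde} is the incompressible porous media (IPM) equation. We show that no choice of real-analytic fields $\xi_i$ makes it globally well-posed for smooth data.

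\subsection{Background and motivations}

Flandoli, Gubinelli and Priola \cite{FGP} showed that transport noise restores well-posedness of the linear transport equation with a rough drift. Bethencourt de Le\'on and Takao \cite{BT} extended this to differential forms and to non-constant $\xi_i$, and showed that the noise also prevents blow-up. This noise is the one produced by Holm's variational principle \cite{Holm}, where the transport equation is coupled to a law for the velocity.

As explained in \cite{BT}, the purpose of this line of research is to understand such nonlinear systems. Local well-posedness is known for inviscid incompressible examples \cite{AB,CFH}, but it does not say whether the noise prevents singularities. We answer this question for \eqref{spde}, which is the equation of \cite{BT} for forms of degree zero, closed by Darcy's law.

\subsection{Physical interpretation}

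Equation \eqref{spde} is the counterpart of the inviscid Boussinesq system in which friction replaces inertia. We describe the blow-up mechanism informally.

A density wave of very high frequency is a stack of thin layers. If the layers are tilted by a small angle $\beta$, they slide past each other. A wave of much higher frequency, placed where heavy fluid lies above light fluid, grows until this sliding has turned it around. Its total gain is about $e^{\pi/\beta}$. As its growth ends, its own layers pass through the horizontal position, so it can amplify a third wave, and so on.

The gain is very sensitive to $\beta$, and hence to the noise. Too small a gain stops the cascade. Too large a gain takes the wave out of the regime that we can describe. We therefore spread each wave over the whole torus, so that it is turned around at different times in different places. While the parent wave approaches the horizontal position, the available gain increases gradually. We stop the first time it is large enough somewhere. This works unless a larger gain becomes available abruptly, and a monotonicity argument shows that this happens for few values of one parameter.

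\subsection{Overview of related results}

For viscous fluids, suitably strong transport noise prevents blow-up with high probability. This was shown by Flandoli and Luo \cite{FL} for the 3D Navier--Stokes equations in vorticity form, and by Agresti \cite{Ag} in velocity form. Agresti, Butori and Luongo \cite{ABL} treat Lie transport noise with logarithmic hyperdissipation. For inviscid fluids, there are positive results for spatially rough noise \cite{CM,BG} and for pseudo-transport noise \cite{JR}.

In the negative direction, shocks still form in the Burgers equation with transport noise \cite{ABT}, where the gradient obeys a closed equation along characteristics. Convex integration gives non-unique weak solutions of the Euler equations with transport noise \cite{HLP}, but says nothing about smooth ones.

In the deterministic setting, C\'ordoba and Mart\'inez-Zoroa \cite{CMZ} constructed singularities for IPM with a source, using a cascade of oscillatory layers. Blow-up from smooth data without forcing has since been obtained for the Euler equations \cite{OAI,ABC}, and for IPM by Zheng \cite{Zh}. The strategy of successive amplification, with initial increments that are summable in every norm, is due to these works. We also use classical ideas: short-wave instability \cite{LH}, superposed plane waves \cite{FaH}, and phases treated as independent variables \cite{JMR}. No theorem from these papers is needed below.

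For constant $\xi_i$ the noise is a translation, and the problem is deterministic. For general $\xi_i$ it deforms every layer by a random amount. A deterministic construction can choose each wave knowing the evolution of the earlier ones, and this is no longer possible.

\subsection{Contributions}

In this article, we:
\begin{enumerate}
\item Prove blow-up from deterministic smooth data for \eqref{spde}, for every real-analytic incompressible transport noise (Theorem \ref{main}). To our knowledge, this is the first such result for an incompressible fluid model.
\item Construct one family of smooth data such that, for every small analytic stirring of the fluid, most members of the family blow up (Theorem \ref{pathwise}).
\end{enumerate}
The two main ingredients are the selection argument of Section \ref{sec:amp} and a forward-in-time construction of approximate solutions in Section \ref{sec:approx}. The latter uses a Galerkin system in the phase variables in place of a high-order expansion.

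\section{Preliminaries}

\subsection{Analytic functions on the torus}

For $0<\mu\le1$ and $d\le4$, let $\U(\mu)$ be the set of $p\in(\mathbb C/2\pi\mathbb Z)^d$ with $|\im p_i|\le\mu$ for all $i$. For $f$ holomorphic on $\U(\mu)$, put
\[
\|f\|_\mu=\sup_{|y_i|\le\mu}\|f(\cdot+iy)\|_{L^2(\T^d)} .
\]
Let $\Pi_L$ be the projection onto the Fourier modes with $|m|_1\le L$. On each shifted torus $\T^d+iy$, both $\Pi_L$ and averaging in one variable are orthogonal projections. If $f=\Pi_Lf$, then
\begin{equation}\label{bern}
\sup_{\U(\mu)}\big(|f|+|\nabla f|+|\nabla^2f|\big)\le CL^C\|f\|_\mu .
\end{equation}
If $\Pi_Lf=0$, the exponential decay of the Fourier coefficients gives
\begin{equation}\label{tail}
\sup_{\U(\mu/2)}|f|\le C\mu^{-4}e^{-L\mu/4}\sup_{\U(\mu)}|f| .
\end{equation}

\subsection{Notations}

We write $\nabla^\perp=(-\partial_2,\partial_1)$ and $\{f,g\}=\nabla^\perp f\cdot\nabla g$. Averages in one variable are denoted by $\langle\cdot\rangle_\theta$. Matrices carry the operator norm. Constants $C$, and those in $O(\cdot)$, depend only on the numbers $\gamma,r_0$ of Hypothesis \ref{hpath}, unless stated otherwise.

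Let $R_{-8}=R$ be large and $R_{i+1}=R_i^{\log R_i}$. For $j\ge-2$, set
\[
P_j=R_{4j},\quad \ell_j=R_{4j+1},\quad \Gamma_j=R_{4j+2},\quad D_j=R_{4j+3},\quad k_{j+1}=\lceil e^{\ell_j}\rceil .
\]
The $j$-th wave will have frequency $k_j$, and its gradient will exceed $D_j$. The deformation caused by the earlier waves will be bounded by $P_j$. The next wave will gain a factor $e^{\pi\Gamma_j}$.

When $j\ge0$ is fixed, we omit it and use a prime for $j+1$. We also put
\[
\kappa=k_{j-1},\qquad k=k_j,\qquad K=k_{j+1}.
\]
We write $A\ll B$ if, for each fixed $C$, we have $CA^C\le B$ for all $j$ once $R$ is large. Since $\log R_{i+20}=(\log R_i)^{2^{20}}$, we have
\begin{equation}\label{scales}
P\ll\Gamma\ll D\ll P'\ll\ell'\ll D'\ll\kappa\ll k\ll K,\qquad e^{P^C}\ll K\ll e^{\Gamma}.
\end{equation}
Only finitely many constants occur below, none depends on $j$, and $R$ is chosen last.

\subsection{Results from stochastic analysis}\label{sec:stoch}

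Let $\phi_t$ be the flow of $\dd\phi_t=\sum_i\xi_i(\phi_t)\circ\dd W_t^i$. For smooth divergence-free $\xi_i$, it is almost surely a continuous path of smooth area-preserving diffeomorphisms \cite{Ku}.

Let $\|\mathbf W\|$ be the homogeneous $\frac25$-H\"older norm on $[0,1]$ of the Stratonovich lift of $W$. We use two facts from rough path theory \cite[Chapters 3, 8 and 9]{FH}.
\begin{itemize}
\item[(R1)] $\|\mathbf W\|<\infty$ almost surely, and $\mathbb P(\|\mathbf W\|<e)>0$ for every $e>0$.
\item[(R2)] Take vector fields on $\mathbb R^d$ that are bounded with all their derivatives, and let $\nu>0$. The Stratonovich flow driven by $\nu W$ is almost surely the locally uniform limit of the flows driven by the dyadic piecewise linear interpolations of $\nu W$. On $\{\nu\|\mathbf W\|\le1\}$ it satisfies $|\phi_t(x)-\phi_s(x)|\le C\nu\|\mathbf W\||t-s|^{2/5}$ for $s,t\in[0,1]$, with $C$ depending only on the vector fields.
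\end{itemize}

\section{Assumptions and main results}

\subsection{Assumptions}

\begin{hypothesis}\label{hnoise}
The vector fields $\xi_1,\dots,\xi_N$ on $\T^2$ are real-analytic and divergence-free.
\end{hypothesis}

This includes every incompressible noise with finitely many Fourier modes, whether or not it satisfies the parabolicity condition of \cite{BT}. The second hypothesis concerns a single path.

\begin{hypothesis}\label{hpath}
Fix $\gamma,r_0\in(0,1]$ and $\varepsilon_*>0$. The maps $\phi_t$, $t\in[0,1]$, are area-preserving diffeomorphisms of $\T^2$ with $\phi_0=\mathrm{id}$. The maps $\phi_t-\mathrm{id}$ are periodic and holomorphic on $\U(r_0)$, and $|\phi_t-\phi_s|\le\varepsilon_*|t-s|^\gamma$ there.
\end{hypothesis}

\subsection{Notions of solution}

For a matrix field $F$ with $\det F=1$, put $A=F^{-1}F^{-T}$ and $B=F^{-1}e_1$. By the It\^o--Wentzell formula, composition with $\phi_t$ turns smooth solutions of \eqref{spde} into solutions of the random PDE
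\begin{equation}\label{rpde}
\partial_t\rho+\{\psi,\rho\}=0,\qquad \dv(A\nabla\psi+B\rho)=0,\qquad F=\nabla\phi_t .
\end{equation}

\begin{definition}[Lifespan]
Given a path $\phi$ and $\rho_0\in C^\infty(\T^2)$, the lifespan $T^*$ is the supremum of the times $T$ such that \eqref{rpde} has a solution $\rho\in C^1([0,T];C^\infty(\T^2))$ with $\rho(0)=\rho_0$.
\end{definition}

\begin{remark}
The map $\rho\mapsto\nabla^\perp\psi$ in \eqref{rpde} is a singular integral of order zero, conjugated by a smooth diffeomorphism. The usual energy method (see \cite{CGO}) therefore applies path by path. It gives $T^*>0$, uniqueness, and $\int_0^{T^*}\|\nabla\rho\|_{L^\infty}\dd t=\infty$ whenever $T^*<\infty$. Our proofs do not use these facts.
\end{remark}

\subsection{Main results}

\begin{theorem}[Blow-up with transport noise]\label{main}
Assume Hypothesis \ref{hnoise}.
\begin{enumerate}
\item For all $T,\varepsilon>0$, there is a deterministic $\rho_0\in C^\infty(\T^2)$ with $\mathbb P(T^*\le T)\ge1-\varepsilon$.
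\item Every neighbourhood of $0$ in $C^\infty(\T^2)$ contains a deterministic $\rho_0$ with $\mathbb P(T^*<\infty)>0$.
\end{enumerate}
\end{theorem}

This follows from a pathwise statement. We equip $[0,1]^{\mathbb N}$ with the product Lebesgue measure.

\begin{theorem}[Pathwise blow-up]\label{pathwise}
Let $\gamma,r_0\in(0,1]$ and $\varepsilon>0$. There exist $\varepsilon_*>0$ and a continuous map $\mathbf s\mapsto\rho_0^{\mathbf s}$ from $[0,1]^{\mathbb N}$ to $C^\infty(\T^2)$ with the following property. For every path satisfying Hypothesis \ref{hpath}, and all $\mathbf s$ in a set of measure at least $1-\varepsilon$ depending on the path, equation \eqref{rpde} has no smooth solution on $[0,1]$ with datum $\rho_0^{\mathbf s}$. These sets are the sections of a Borel set of pairs $(\phi,\mathbf s)$.
\end{theorem}

\begin{remark}
Theorem \ref{main} rules out almost sure global regularity, even for small data and strong noise. It does not exclude that strong noise makes blow-up unlikely for a fixed datum. The proof uses the analyticity of the $\xi_i$. It also uses that the wave amplitudes solve a scalar ODE, so it does not settle the same question for the Boussinesq or Euler equations.
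\end{remark}

\section{Regularity of the stochastic flow}

\begin{lemma}\label{flow}
Assume Hypothesis \ref{hnoise}. There is $r_0\in(0,1]$ with the following property. Fix $\varepsilon_*>0$, and let $p(T)$ be the probability that $(\phi_{Tt})_{t\in[0,1]}$ satisfies Hypothesis \ref{hpath} with $\gamma=2/5$. Then $p(T)>0$ for all $T>0$, and $p(T)\to1$ as $T\to0$.
\end{lemma}

\begin{proof}
Choose $r_0$ so that the $\xi_i$ are holomorphic on $\U(4r_0)$. Cut them off smoothly outside $\U(3r_0)$, and regard them as vector fields on $\mathbb R^4$. The path $\phi_{T\cdot}$ has the law of the flow driven by $\sqrt T\,W$.

Suppose that $\sqrt T\|\mathbf W\|$ is below a small constant depending on $\varepsilon_*$ and the $\xi_i$. By (R2), the H\"older bound in Hypothesis \ref{hpath} holds, and the flow maps $\U(3r_0/2)$ into $\U(2r_0)$. The approximating flows then eventually map $\U(3r_0/2)$ into $\U(3r_0)$ at all times. They are therefore holomorphic there, and so is their limit. Now apply (R1).
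\end{proof}

\section{Existence of approximate solutions}\label{sec:approx}

In this section and the next, $\phi$ is a fixed path satisfying Hypothesis \ref{hpath} with $\varepsilon_*=k_1^{-3}$.

\subsection{The initial data}

Given $\mathbf s=(s_j)_{j\ge1}$, put $\alpha_0=\delta_0=0$, $\alpha_1=D_1/4$, and
\[
\delta_j=(-1)^j\frac{e^{-s_j}}{D_j},\qquad \alpha_{j+1}=\alpha_jD_{j+1}^2e^{-\pi\Gamma_j},\qquad j\ge1 .
\]
By \eqref{scales}, $\alpha_{j+1}\le e^{-\Gamma_j}$ for $j\ge1$. Starting from $f_{-1}=24\sin a_1$ and $\Phi_0=12a_1+a_2$, define
\begin{equation}\label{data}
f_j=f_{j-1}+\frac{\alpha_j}{k_j}\sin(k_j\Phi_j),\qquad \Phi_{j+1}=\Phi_j+\delta_jf_j,\qquad j\ge0 .
\end{equation}
The functions $f_j$ and $\Phi_j-\Phi_0$ are periodic, and depend only on $s_1,\dots,s_{j-1}$.

\begin{lemma}\label{datalemma}
For $j\ge0$ we have $\{\Phi_j,f_{j-1}\}=c$, where $c(a):=-24\cos a_1$, and
\begin{equation}\label{databound}
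|\nabla\Phi_j-(12,1)|\le5,\qquad |\nabla f_{j-1}|\le P_j\qquad\text{on }\U(k_{j-1}^{-2}).
\end{equation}
The $f_j$ converge in $C^\infty$, uniformly in $\mathbf s$, to a limit $\rho_0^{\mathbf s}$. Moreover, $|\rho_0^{\mathbf s}-f_j|\le k_{j+1}^{-2}$ for $j\ge1$.
\end{lemma}

\begin{proof}
By \eqref{data}, $\{\Phi_{j+1},f_j\}=\{\Phi_j,f_j\}=\{\Phi_j,f_{j-1}\}$, which gives the first claim.

If \eqref{databound} holds up to $j$, then $|\im k_j\Phi_j|\le C/k_j$ on $\U(k_j^{-2})$. Hence $|\nabla f_j-\nabla f_{j-1}|\le1.01\,\alpha_j|\nabla\Phi_j|$ there. This gives $|\nabla f_0|\le25$ and $|\nabla f_j|\le4D_1$ for $j\ge1$. Thus $|\nabla\Phi_{j+1}-\nabla\Phi_0|\le4D_1\sum_{i\ge1}D_i^{-1}\le5$, which closes the induction.

By the Cauchy estimates, $\|f_j-f_{j-1}\|_{C^m}\le C_m\alpha_jk_j^{2m}$. This is summable for each $m$, because $\Gamma_j/\ell_j\to\infty$. The last claim follows from $K\ll e^\Gamma$.
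\end{proof}

Since $\partial_1\Phi\ge7$, the phase $k\Phi$ takes every value modulo $2\pi$ within distance $1/k$ of any point. We will use this repeatedly.

\subsection{Frames and stages}

A \emph{frame} is a family $X_t=\phi_t\circ Y_t$, where $Y_t$ is the flow of $\nabla^\perp H$ for a periodic function $H$, continuous in time and smooth in space. Its \emph{generator} is $h=H\circ Y$. We denote the labels by $a$. After composition with $Y_t$, the left-hand sides of \eqref{rpde} become
\begin{equation}\label{res}
\mathcal T=\partial_t\rho+\{\psi-h,\rho\},\qquad \mathcal P=\dv(A\nabla\psi+B\rho),\qquad F=\nabla X_t .
\end{equation}
We call these the residuals. If $Z_t$ is the flow of $\nabla^\perp\chi$, then $X_t\circ Z_t$ is a frame with generator $(h+\chi)\circ Z_t$.

We identify $\mathbb R^2$ with $\mathbb C$. To a frame and an index $j$ we associate, at real labels,
\begin{equation}\label{ray}
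w=F^{-T}\nabla\Phi,\quad n=F^{-T}\nabla f_{j-1},\quad z=\frac cw,\quad \lambda=\re z,\quad g=\alpha\exp\int_0^t\lambda\,\dd t' .
\end{equation}
Here $kw$ is the physical wave vector of the $j$-th wave, $\lambda=cw_1/|w|^2$ is its growth rate, and $g/k$ is its amplitude.

We treat the phase $\theta=k\Phi(a)$ as an independent variable. For functions of $(a,\theta)\in\T^3$, we replace $\nabla$ by
\[
\D=\nabla_a+k\nabla\Phi\,\partial_\theta
\]
in all brackets and residuals. The bracket formed with $\nabla_a$ alone is written $\{\cdot,\cdot\}_a$. Restricting to any surface $\theta=k\Phi(a)+\mathrm{const}$ gives back \eqref{res}.

\begin{definition}[Stage]
A \emph{stage of order $j$} on $[0,T]\subset[0,1]$ consists of a frame $X$ and real functions $r,\chi$ of $(t,a,\theta)$. We set
\[
\rho=f_{j-1}+r,\qquad \psi=h+\chi .
\]
We require $F,h,r,\partial_tr,\chi$ to be continuous in $t$ and holomorphic on $\U(\kappa^{-2})$, with the following bounds there.
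\begin{itemize}
\item[(S1)] $|F|\le P$ and $|F_t-F_s|\le P|t-s|^\gamma$.
\item[(S2)] $|\langle r\rangle_\theta|+|\langle\chi\rangle_\theta|\le k^{-3/2}$ and $k|r_\theta|+k^2|\chi_{\theta\theta}|\le D^4$.
\item[(S3)] $r(0)=\alpha k^{-1}\sin\theta$, and $|kr_\theta-g\cos\theta|\le k^{-1/2}$ at real points.
\item[(S4)] $|\mathcal T|+|\mathcal P|\le K^{-2}$.
\end{itemize}
\end{definition}

A stage of order $0$ on $[0,1]$ is given by $H=24\cos x_1$ and $r=\chi=0$. Indeed, $Y_t(a)=(a_1,a_2-24t\sin a_1)$ and $\mathcal T=0$. The residual $\mathcal P$ vanishes when $\phi=\mathrm{id}$, so it is $O(\varepsilon_*)$ in general.

\subsection{The next frame}

Fix a stage of order $j$. The operator $\{\chi,\cdot\}$ is differentiation along the vector field $v$ on $\T^3$ with components
\[
v^a=\nabla_a^\perp\chi+k\chi_\theta\nabla^\perp\Phi,\qquad v^\theta=k\{\chi,\Phi\}_a .
\]
We write $vf=\{\chi,f\}$. The flow $Z_t=(Z_t^a,Z_t^\theta)$ of $v$ preserves $\theta-k\Phi(a)$, and is Hamiltonian on each level set of this function. With $\iota(a)=(a,k\Phi(a))$, we define the next frame by
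\[
X'_t=X_t\circ Z_t^a\circ\iota .
\]
Let $w',z',\lambda',g'$ be the quantities \eqref{ray} for $X'$ and $j+1$. We also transport the initial density and the next phase:
\[
\rho^\flat=\rho(0)\circ Z_t^{-1},\qquad \Psi=\big(\Phi+\delta\rho(0)\big)\circ Z_t^{-1}.
\]
Thus $\rho^\flat\circ Z_t\circ\iota=f_j$ and $\Psi\circ Z_t\circ\iota=\Phi'$.

\begin{lemma}\label{frame}
The frame $X'$ satisfies {\rm(S1)} with $P'$ on $\U(k^{-2})$. At real labels,
\begin{equation}\label{recursion}
w'=\big(1+\delta g\cos(k\Phi)\big)w+\delta n+O(k^{-1/3}).
\end{equation}
\end{lemma}

\begin{proof}
The bounds below hold on $\U(\kappa^{-2}/2)$. We obtain them through finitely many intermediate strips, where each derivative costs a factor $C\kappa^2$.

By (S2), $|r|\le CD^4/k$, $|\chi|\le2k^{-3/2}$ and $|\chi_\theta|\le CD^4k^{-2}$. Hence
\begin{equation}\label{vsmall}
|v^a|\le\kappa^Ck^{-1},\qquad |v|+|Z_t^{\pm1}-\mathrm{id}|\le\kappa^Ck^{-1/2}.
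\end{equation}
It follows that
\[
\partial_tZ^a=v^a\circ Z=k\chi_\theta\nabla^\perp\Phi+O(\kappa^Ck^{-3/2}),
\]
and so $|\partial_t\D Z^a|\le CD^4$. Now $F'=\big(F(Z^a)\,\D Z^a\big)\circ\iota$, and $\iota$ maps $\U(k^{-2})$ into $\U(C/k)$. This gives (S1) for $X'$ with constant $CPD^4\le P'$.

Since $(\partial_t+v)\rho=\mathcal T$, we have
\begin{equation}\label{flat}
|\rho-\rho^\flat|\le K^{-2}.
\end{equation}
Conservation of $\theta-k\Phi$ and \eqref{vsmall} give $\Phi\circ Z_t^{-1}=\Phi+O(\kappa^Ck^{-3/2})$. Therefore $\Psi=\Phi+\delta\rho+O(\kappa^Ck^{-3/2})$, and
\begin{equation}\label{DPsi}
\D\Psi=(1+\delta kr_\theta)\nabla\Phi+\delta\nabla f_{j-1}+O(\kappa^Ck^{-1/2}).
\end{equation}
Finally, $w'=(F^{-T}\D\Psi)\circ Z_t\circ\iota$. Thus \eqref{recursion} follows from \eqref{DPsi}, \eqref{vsmall} and (S3).
\end{proof}

\subsection{Adding a wave}

The next proposition continues the construction for as long as the predicted amplitude $g'$ stays below a cap.

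The difficulty is that the new wave drives a mean flow of size about $K^{-2}$. A general stability estimate allows this flow to grow by a factor $e^{D^C}$, which is far too large. However, the mean flow depends smoothly on $(a,\theta)$. We show that such perturbations grow at most by $e^{P^C}$.

\begin{proposition}\label{add}
Consider a stage of order $j\ge0$ on $[0,T]$. Let $T'\le T$, and assume that $g'\le D'^3$ on $[0,T']\times\T^2$. Then there is a stage of order $j+1$ on $[0,T']$ with frame $X'$.
\end{proposition}

\begin{proof}
Put $\mu=\kappa^{-3}$ and $L=\kappa^4$. We write $\Pi=\Pi_L$ and $\|\cdot\|=\|\cdot\|_\mu$.

\medskip\noindent\textbf{Step 1. The envelope.} On $\T^3$ define
\[
q=A\D\Psi\cdot\D\Psi,\qquad b=\frac{B\cdot\D\Psi}{q},\qquad \hat c=c\circ Z_t^{-1}=\{\Psi,\rho^\flat\}.
\]
The last identity holds because $Z_t$ preserves brackets. Let $G$ solve
\[
(\partial_t+v)G=\hat c\,b\,G,\qquad G(0)=\alpha' .
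\]
Then $q\circ Z_t\circ\iota=|w'|^2\ge49P'^{-2}$ and $G\circ Z_t\circ\iota=g'$.

The surface $\iota(\T^2)$ is invariant under $Z_t$, and every point of $\U(4\mu)$ lies within $C\mu$ of it. By \eqref{DPsi}, $|\nabla q|\le P'^C\kappa^2$ on $\U(\kappa^{-2}/4)$. Hence, on $\U(4\mu)$,
\[
|q|\ge P'^{-2},\qquad |b|\le P'^C,\qquad |\nabla b|\le P'^C\kappa^2 .
\]
Integrating along $Z_t$, we obtain on $\U(2\mu)$
\begin{equation}\label{G}
|\nabla\log G|\le P'^C\kappa^2,\qquad\text{and so}\qquad 0<|G|\le2D'^3\quad\text{for }t\le T'.
\end{equation}

\medskip\noindent\textbf{Step 2. The Galerkin system.} We introduce the phase $\Theta=K\Psi$ as a fourth variable. Let $\D^+=\D+K\D\Psi\,\partial_\Theta$, with bracket $\{\cdot,\cdot\}^+$. We look for
\[
\rho^+=\rho+\vartheta+K^{-1}GV,\qquad \psi^+=\psi+\varphi+K^{-2}G\,\Xi,\qquad \Xi:=U-b\,\partial_\Theta^{-1}V .
\]
The unknowns $\vartheta,\varphi,V,U$ lie in the range of $\Pi$. The first two do not depend on $\Theta$, and $\varphi$ has mean zero. The functions $V$, $U$ and $\partial_\Theta^{-1}V$ have mean zero in $\Theta$.

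Since $(\partial_t+v)\Psi=0$, the residuals in the frame $X$ are
\[
\mathcal T^+=(\partial_t+v)\rho^++\{\psi^+-\psi,\rho^+\}^+,\qquad \mathcal P^+=\D^+\cdot(A\D^+\psi^++B\rho^+).
\]
Write
\[
\mathcal Q=(KG)^{-1}\{G\Xi,GV\}^+=\Xi_\Theta\{\Psi,GV\}+V_\Theta\{G\Xi,\Psi\}+(KG)^{-1}\{G\Xi,GV\}.
\]
The averages of $\mathcal T^+$ and $\mathcal P^+$ in $\Theta$ are
\begin{align*}
E_1&=(\partial_t+v)\vartheta+\{\varphi,\rho+\vartheta\}+K^{-2}G\langle\mathcal Q\rangle_\Theta+\mathcal T,\\
E_2&=\D\cdot(A\D\varphi+B\vartheta)+\mathcal P .
\end{align*}
We define $E_3,E_4$ by $\mathcal T^+=E_1+K^{-1}GE_3$ and $\mathcal P^+=E_2+qGE_4$. The equation for $G$ and the identity $\Xi_\Theta+bV=U_\Theta$ give
\begin{align*}
E_3&=(\partial_t+v)V+\hat c\,U_\Theta+\Xi_\Theta\{\Psi,\rho-\rho^\flat+\vartheta\}+G^{-1}\{\varphi,GV\}^+\\
&\qquad+K^{-1}\big(G^{-1}\{G\Xi,\rho+\vartheta\}+\mathcal Q-\langle\mathcal Q\rangle_\Theta\big),\\
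E_4&=U_{\Theta\Theta}+K^{-1}\mathcal R(\Xi,V).
\end{align*}
Here $\mathcal R$ is a linear differential operator of order two. Its coefficients do not depend on $\Theta$ and are bounded by $k^C$ on $\U(\mu)$. In $E_3$ and $E_4$, the factor $G^{-1}$ only produces derivatives of $\log G$, so no lower bound on $|G|$ is needed.

We solve
\begin{equation}\label{galerkin}
\Pi E_1=\Pi E_2=\Pi E_3=\Pi E_4=0,\qquad \vartheta(0)=0,\quad V(0)=\sin\Theta .
\end{equation}

\medskip\noindent\textbf{Step 3. The elliptic equations.} By \eqref{bern} and a Neumann series, $\Pi E_4=0$ determines $U$ linearly from $V$, with
\begin{equation}\label{U}
\|U\|\le k^CK^{-1}\|V\| .
\end{equation}

Write $\vartheta=\vartheta_0+\vartheta_1$ with $\vartheta_0=\langle\vartheta\rangle_\theta$, and split $\varphi$ in the same way. Since $A$, $B$ and $\nabla\Phi$ do not depend on $\theta$, the equation $\Pi E_2=0$ splits accordingly. On a shifted torus in $\U(\mu)$, these coefficients differ from their values at the corresponding real points by at most $P^C/\kappa$. In particular, $\re(A\xi\cdot\bar\xi)\ge\frac12P^{-2}|\xi|^2$ for $\xi\in\mathbb C^2$, and $\re(A\nabla\Phi\cdot\nabla\Phi)\ge P^{-2}$.

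On this torus, we test the two equations against the complex conjugates of $\varphi_0$ and $\varphi_1$. The first test is the standard elliptic energy estimate. In the second, we bound every $a$-derivative by \eqref{bern} and use $\|\varphi_1\|_{L^2}\le\|\partial_\theta\varphi_1\|_{L^2}$. With $e=k\|\partial_\theta\varphi_1\|_{L^2}$, this gives
\[
P^{-2}e^2\le\kappa^Ck^{-1}e^2+P^C\big(\|\vartheta_1\|+K^{-2}\big)e .
\]
Therefore
\begin{equation}\label{ell}
\|\nabla\varphi_0\|\le P^C\big(\|\vartheta_0\|+K^{-2}\big),\qquad k\|\partial_\theta\varphi_1\|\le P^C\big(\|\vartheta_1\|+K^{-2}\big).
\end{equation}
The same estimates show that $\varphi\mapsto\Pi\D\cdot(A\D\varphi)$ is injective, and hence bijective, on the mean-zero polynomials in the range of $\Pi$. The other terms in $E_2$ are divergences and have mean zero. So $\Pi E_2=0$ determines $\varphi$ from $\vartheta$.

Thus \eqref{galerkin} is a finite-dimensional ODE for $(\vartheta,V)$, with a polynomial right-hand side and continuous coefficients.

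\medskip\noindent\textbf{Step 4. A priori bounds.} We work on the maximal subinterval of $[0,T']$, starting at $0$, on which
\[
M:=\|\vartheta_0\|+D^{-4}\|\vartheta_1\|\le K^{-7/4},\qquad \|V-\sin\Theta\|\le1 .
\]
Expanding the bracket, we find
\[
\{\varphi,\rho\}=\{\varphi_0,f_{j-1}\}_a+\big(kr_\theta\{\varphi_0,\Phi\}_a+kc\,\partial_\theta\varphi_1\big)+\mathcal E,
\]
where
\[
\mathcal E=\{\varphi_0,r\}_a+\{\varphi_1,\rho\}_a+k\,\partial_\theta\varphi_1\{\Phi,r\}_a+kr_\theta\{\varphi_1,\Phi\}_a .
\]
We estimate these terms with \eqref{ell} and (S2). Up to errors $k^CK^{-2}$:
\begin{itemize}
\item the first term has norm at most $P^C\|\vartheta_0\|$;
\item the term in parentheses has mean zero in $\theta$, and norm at most $P^C(D^4\|\vartheta_0\|+\|\vartheta_1\|)$;
\item $\|\mathcal E\|+\|v\vartheta\|\le\kappa^Ck^{-1/2}\|\vartheta\|\le M$, by \eqref{bern} and \eqref{vsmall}.
\end{itemize}
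The large factor $D^4$ thus enters only the equation for $\vartheta_1$, where the weight in $M$ absorbs it. The terms $\{\varphi,\vartheta\}$, $K^{-2}G\langle\mathcal Q\rangle_\Theta$ and $\mathcal T$ are bounded by $k^CK^{-2}$. Hence
\[
M(t)\le\int_0^t\big(P^CM+k^CK^{-2}\big)\dd t' .
\]
Gr\"onwall's inequality and \eqref{scales} give $M\le e^{P^C}k^CK^{-2}\le\frac12K^{-7/4}$.

We now have $\|\vartheta\|+\|\varphi\|\le k^CK^{-7/4}$. Together with \eqref{flat}, \eqref{G} and \eqref{U}, this shows that $E_3=(\partial_t+v)V+O(k^CK^{-3/4})$. Moreover, $v\sin\Theta=0$, and $v$ has norm at most $1$ on the range of $\Pi$. Therefore
\[
\|V-\sin\Theta\|\le k^CK^{-3/4}\le K^{-2/3}.
\]
Both assumed bounds have been strictly improved. So the solution exists on $[0,T']$ and obeys them.

\medskip\noindent\textbf{Step 5. The new stage.} The $E_i$ are bounded by $K^C$ on $\U(\mu)$, and $\Pi E_i=0$. By \eqref{tail} and $\ell'\ll\kappa$,
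\[
|\mathcal T^+|+|\mathcal P^+|\le K^Ce^{-\kappa/4}\le k_{j+2}^{-2}\qquad\text{on }\U(\mu/2).
\]
The map $Z_t\circ\iota$ sends $\U(k^{-2})$ into $\U(\mu/2)$. Define
\[
r'(t,a,\Theta)=(\rho^+-\rho^\flat)\big(t,Z_t\iota(a),\Theta\big),\qquad \chi'(t,a,\Theta)=(\psi^+-\psi)\big(t,Z_t\iota(a),\Theta\big).
\]
The generator of $X'$ is $\psi\circ Z_t\circ\iota$. In this frame, $\rho^\flat$ becomes $f_j$, and the surfaces $\Theta=K\Psi+\mathrm{const}$ become $\Theta=K\Phi'+\mathrm{const}$. So the new residuals are $\mathcal T^+$ and $\mathcal P^+$ evaluated at $(Z_t\iota(a),\Theta)$, which proves (S4).

Lemma \ref{frame} gives (S1), and the initial value of $r'$ is the required one. By Step 4 and \eqref{flat}, the averages of $r'$ and $\chi'$ are $O(k^CK^{-7/4})$. Finally, with right-hand sides evaluated at $(Z_t\iota(a),\Theta)$,
\[
Kr'_\Theta=G\cos\Theta+O(k^CK^{-2/3}),\qquad K^2\chi'_{\Theta\Theta}=-bG\cos\Theta+O(k^CK^{-2/3}).
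\]
By Step 1, these imply (S2) and (S3).
\end{proof}

\section{Amplification of the waves}\label{sec:amp}

We now choose $T'$ so that $g'$ becomes large somewhere, but stays below its cap everywhere. Put $\nu_j=\frac12-2^{-j}$.

\begin{definition}[Unstable stage]
A stage of order $j\ge1$ on $[0,T]$ is \emph{unstable} if the following hold on $[0,T]\times\T^2$.
\begin{itemize}
\item[(U1)] $g\le D^3$.
\item[(U2)] Wherever $g\ge D/2$, we have $c\ge1$ and $(-1)^j\im z\ge-\nu_j|z|$.
\item[(U3)] There is a point $(t_*,a_*)$ at which $g\ge3D$ and $\lambda=0$.
\end{itemize}
\end{definition}

Condition (U3) says that the layers are horizontal at a point where the wave is large. Condition (U2) ensures that the next wave is turned around where heavy fluid lies above light fluid.

\begin{lemma}\label{base}
There is an unstable stage of order $1$ on $[0,1]$.
\end{lemma}

\begin{proof}
Start from the stage of order $0$, for which $X'=X$. If $\phi=\mathrm{id}$, the quantities \eqref{ray} with index $1$ are
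\[
w=12-ct+i,\qquad g=\frac{\sqrt{145}\,D_1}{4|w|},\qquad \im z=-\frac c{|w|^2}.
\]
In general, $w$ and $\log g$ differ from these by $O(\varepsilon_*)$. So (U1) holds and Proposition \ref{add} applies.

If $g\ge D_1/2$, then $|12-ct|\le7$. Hence $c\ge5$ and $\im z<0$, which gives (U2). At a label with $c=24$, the function $w_1$ vanishes at some time $\frac12+O(\varepsilon_*)$. There $g\ge3D_1$, because $\sqrt{145}>12$.
\end{proof}

\begin{proposition}\label{amp}
Consider an unstable stage of order $j$ on $[0,T]$. For all $s_j\in[0,1]$ outside a set of measure at most $2\Gamma_j^{-1/2}$, there is an unstable stage of order $j+1$ on an interval $[0,T']\subset[0,T]$.
\end{proposition}

\begin{proof}
By (S1) and \eqref{databound}, the functions $w$, $1/w$, $n$ and $z$ are bounded by $P^C$, and so are their $\gamma$-H\"older seminorms in time. The same holds for the tilt
\[
\beta=|w_1|/|w|,
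\]
which satisfies $|\lambda|=\beta|z|$. Where $g\ge D/2$, we also have $|z|\ge P^{-C}$. Put
\[
\tau=D^{-1/10},\qquad m=\tau\,\Gamma^{-1/2},\qquad d=D^{-1/4}.
\]

\medskip\noindent\textbf{Step 1. Choice of the stopping time.} For $s\in[-\frac12,1]$, let
\[
S(s)=\min\big\{t\le T:\ g(t,a)\ge De^s\text{ and }\beta(t,a)\le1/\Gamma\text{ for some }a\big\}.
\]
By (U2) and (U3), this set contains $t_*$. The function $S$ is nondecreasing, with values in $[0,1]$. Hence
\[
\int_0^1\big(S(s)-S(s-2m)\big)\dd s\le2m .
\]
Outside a set of measure at most $2m/\tau=2\Gamma^{-1/2}$, we therefore have
\begin{equation}\label{good}
S(s)-S(s-2m)<\tau .
\end{equation}
Let $s=s_j$ satisfy \eqref{good}, and set $T'=S(s)+\tau$.

We claim that $T'<T$ and that
\begin{equation}\label{tilt}
\beta(t,a)>\frac1{\Gamma+1}\qquad\text{whenever }t\le T'\text{ and }g(t,a)\ge De^{s-m}.
\end{equation}
Suppose that \eqref{tilt} fails at some $t\le\min(T,T')$. Since $g(0)\le D/4$, we have $t\ge P^{-C}>2\tau$. On $[t-2\tau,t]$, H\"older continuity gives $\beta(\cdot,a)\le1/\Gamma$, and thus $|\lambda|\le P^C/\Gamma$. So $\log g$ varies by at most $2\tau P^C/\Gamma\le m$ on this interval. It follows that
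\[
S(s-2m)\le t-2\tau\le S(s)-\tau,
\]
which contradicts \eqref{good}. Since $\beta(t_*,a_*)=0$, this also shows that $T'<t_*\le T$. The claim is proved.

Now fix a label, and suppose that $g$ reaches the level $De^{s-m}$ by time $T'$. It does so from below, and $\lambda$ cannot vanish at or above this level. From then until $T'$, we therefore have
\begin{equation}\label{mono}
\lambda\ge\frac{|z|}{\Gamma+1}\ge\Gamma^{-2}.
\end{equation}

\medskip\noindent\textbf{Step 2. The new growth rate.} Fix a label $a$, and put
\[
\sigma=-\delta g\cos(k\Phi(a)),\qquad \eta=\frac{\delta n}{w},\qquad \zeta=1-\sigma+\eta .
\]
Then $\dot\sigma=\lambda\sigma$ and $|\sigma(0)|\le\frac14$. Both $\eta$ and its H\"older seminorm in time are bounded by $P^C/D$. Since $\im(\bar wn)=c$, we have $\im\eta=\delta c/|w|^2$. From \eqref{recursion} and $|w'|\ge1/P'$, we get
\begin{equation}\label{zprime}
z'=z/\zeta+O(k^{-1/4}).
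\end{equation}
If $j$ is odd, we replace $z,z',\eta,\zeta$ by their complex conjugates. This does not change $\lambda$ or $\lambda'$. For either parity, where $g\ge D/2$,
\begin{equation}\label{signs}
\im\eta\ge P^{-C}/D,\qquad \im z\ge-\nu_j|z| .
\end{equation}

We write
\[
g'=D'^2e^{I-\pi\Gamma},\qquad I(t)=\log\alpha+\int_0^t\lambda'\,\dd t' .
\]
Where $|1-\sigma|\ge d$, formula \eqref{zprime} gives
\begin{equation}\label{far}
\lambda'=\frac{\lambda}{1-\sigma}+O(D^{-1/3})=\frac{\dd}{\dd t}\log\frac g{|1-\sigma|}+O(D^{-1/3}).
\end{equation}
Let $J=\{t\le T':|1-\sigma|\le d\}$. On $J$ we have $g\ge(1-d)De^s\ge De^{s-m}$. By \eqref{mono}, $J$ is empty or is one interval $[t_1,t_2]$ of length at most $3d\Gamma^2$. In the latter case, $\sigma$ increases on $[t_1,T']$.

For $t\le t_1$, or for all $t\le T'$ if $J$ is empty, \eqref{far} and (U1) yield
\begin{equation}\label{before}
I(t)=\log g(t)+O(\log D)\le C\log D .
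\end{equation}

\medskip\noindent\textbf{Step 3. The crossing.} Suppose that $J\ne\emptyset$. Let $z_\circ,\lambda_\circ,\eta_\circ$ be the values of $z,\lambda,\eta$ at $t_1$, and put $\Lambda=\im z_\circ/\lambda_\circ$. By \eqref{mono}, $|\Lambda|\le\Gamma+1$.

Since $P^C\Gamma^2|J|^\gamma\le D^{-\gamma/5}$, we can freeze the coefficients on $J$. Using \eqref{mono} and \eqref{signs}, we obtain
\[
\frac z\zeta=(1+i\Lambda)\,\frac{\dot\sigma}{1-\sigma+\eta_\circ}\,\big(1+O(D^{-\gamma/5})\big),\qquad \frac{\zeta}{1-\sigma+\eta_\circ}=1+O(D^{-\gamma/5}).
\]
The integral of $\dot\sigma/|1-\sigma+\eta_\circ|$ over $J$ is $O(\log D)$. So the relative error contributes $O(1)$ to $I$. The real part of the main term has the primitive
\[
\Lambda\arg(1-\sigma+\eta_\circ)-\log|1-\sigma+\eta_\circ|,
\]
where arguments are taken in $(0,\pi)$. The logarithm is $O(\log D)$.

At $t_1$ we have $\arg\zeta\le D^{-1/2}$, and $I(t_1)=O(\log D)$ by \eqref{before}. For $t>t_2$ we have $\arg\zeta\ge\pi-D^{-1/2}$, and $I(t)-I(t_2)=O(\log D)$ by \eqref{far}. Altogether,
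\begin{equation}\label{gain}
I(t)=\Lambda\arg\zeta(t)+O(\log D),\qquad t_1\le t\le T'.
\end{equation}

\medskip\noindent\textbf{Step 4. Conditions (U1) and (U2).} By \eqref{before} and \eqref{gain}, $I\le\pi\Gamma+C\log D$ at every label. Hence $g'\le D'^2D^C\le D'^3$. Proposition \ref{add} now provides a stage of order $j+1$ on $[0,T']$, and it satisfies (U1).

Suppose that $g'(t,a)\ge D'/2$. Then $I\ge\pi\Gamma-2\log D'\ge3\Gamma$. By \eqref{before} and \eqref{gain}, this forces $J\ne\emptyset$, $t\ge t_1$ and $\arg\zeta\ge\pi/2$. In particular, $c\ge1$, $\lambda>0$ and $\re\zeta\le0<\im\zeta$. By \eqref{signs},
\[
\im(z\bar\zeta)=\im z\,\re\zeta-\lambda\im\zeta\le\nu_j|z||\zeta| .
\]
Since $|z'|\ge P'^{-C}$, formula \eqref{zprime} gives
\[
\im z'\le(\nu_j+k^{-1/5})|z'|\le\nu_{j+1}|z'| .
\]
After undoing the conjugation, this is (U2) for $j+1$.

\medskip\noindent\textbf{Step 5. Condition (U3).} Let $t_0=S(s)$, and let $a_0$ be a label that realises this minimum. Since $|\delta|g(t_0,a_0)\ge1$, there is a label $a$ within $1/k$ of $a_0$ such that
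\[
-\delta g(t_0,a_0)\cos(k\Phi(a))=1 .
\]
By the Cauchy estimates, $\beta$ and $\log g$ are $\kappa^C$-Lipschitz in the label. Hence, at the label $a$,
\[
|\sigma(t_0)-1|\le k^{-1/2},\qquad \beta(t_0)\le\Gamma^{-1}+k^{-1/2}.
\]
So $t_0\in J$. Since $|J|<\tau$, we have $t_2<T'$, and thus $\sigma(t_2)=1+d$.

H\"older continuity gives $\beta(t_1)\le\Gamma^{-1}+\Gamma^{-3}$. So $|\im z_\circ|>\frac12|z_\circ|$, and \eqref{signs} shows that $\im z_\circ>0$. Therefore
\[
\Lambda=\frac{\sqrt{1-\beta(t_1)^2}}{\beta(t_1)}\ge\Gamma-1 .
\]
By \eqref{gain}, $g'(t_2)\ge D'^2D^{-C}\ge3D'>g'(0)$. By \eqref{far} and \eqref{mono}, $\lambda'(t_2)\le1-\Gamma^{-2}/d<0$. So $g'(\cdot,a)$ attains its maximum over $[0,t_2]$ at an interior time. At that time, $g'\ge3D'$ and $\lambda'=0$.
\end{proof}

\section{Blow-up of the solutions}

\subsection{Blow-up for a fixed path}

\begin{proof}[Proof of Theorem \ref{pathwise}]
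Take $R$ so large that the results above hold and $\sum_{j\ge1}2\Gamma_j^{-1/2}\le\varepsilon$. Put $\varepsilon_*=k_1^{-3}$. The data $\rho_0^{\mathbf s}$ of Lemma \ref{datalemma} depend continuously on $\mathbf s$, and do not depend on $\phi$.

\medskip\noindent\textbf{Step 1. The good parameters.} Start from Lemma \ref{base}, and apply Proposition \ref{amp} for as long as \eqref{good} holds. The stage of order $j$ depends only on $\phi$ and $s_1,\dots,s_{j-1}$. This dependence is Borel, since the stage is obtained by solving ODEs and linear systems and by taking first hitting times of closed sets.

By Fubini's theorem, the construction never stops for a set of $\mathbf s$ of measure at least $1-\varepsilon$. Fix such an $\mathbf s$. Suppose, for a contradiction, that \eqref{rpde} has a smooth solution $(\rho^*,\psi^*)$ on $[0,1]$ with datum $\rho_0^{\mathbf s}$. Constants $C_*$ may depend on this solution, but not on $j$.

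\medskip\noindent\textbf{Step 2. Comparison with the stages.} Restrict the stage of order $j\ge1$ to $\theta=k\Phi(a)$, and compose it with $Y_t^{-1}$. This gives a pair $(\rho_j,\psi_j)$ that solves \eqref{rpde} up to errors bounded by $K^{-2}$. The difference $e=\rho^*-\rho_j$ satisfies
\[
\partial_te+\{\psi_j,e\}+\{\psi^*-\psi_j,\rho^*\}=O(K^{-2}),\qquad |e(0)|\le K^{-2}.
\]
The elliptic equation gives $\|\nabla(\psi^*-\psi_j)\|_{L^2}\le C(\|e\|_{L^2}+K^{-2})$. The term $\{\psi_j,e\}$ does not contribute to the $L^2$ energy estimate. So only the gradient of $\rho^*$ enters Gr\"onwall's inequality, and
\begin{equation}\label{close}
\|e(t)\|_{L^2}\le C_*K^{-2}
\end{equation}
on the whole time interval of the stage.

\medskip\noindent\textbf{Step 3. Conclusion.} Let $(t_*,a_*)$ be as in (U3). Within distance $2/k$ of $a_*$ there is a disc of radius $1/(Ck)$ on which $\cos(k\Phi)\ge\frac12$ and $g(t_*,\cdot)\ge D$. By (S2), (S3) and \eqref{databound}, on this disc
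\[
\partial_1(\rho_j\circ Y_{t_*})=\partial_1f_{j-1}+\partial_{a_1}r+kr_\theta\,\partial_1\Phi\ge D .
\]
Choose a smooth $\varsigma\ge0$ supported in the disc, with $\int\varsigma=1$ and $\|\nabla\varsigma\|_{L^2}\le Ck^2$. The map $Y_{t_*}$ preserves area, and $|\nabla Y_{t_*}|\le CP$. Integrating by parts and using \eqref{close}, we find
\[
D\le\int\varsigma\,\partial_1(\rho^*\circ Y_{t_*})+\int\partial_1\varsigma\;e\circ Y_{t_*}\le C_*P+C_*k^2K^{-2}.
\]
This is impossible for large $j$, because $D_j/P_j\to\infty$.
\end{proof}

\subsection{Blow-up for the stochastic equation}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\varepsilon<1$. Apply Theorem \ref{pathwise} with $\gamma=2/5$, with $r_0$ from Lemma \ref{flow}, and with $\varepsilon/2$ in place of $\varepsilon$.

If $\rho$ solves \eqref{rpde} on $[0,T]$ with datum $T^{-1}\rho_0^{\mathbf s}$, then $T\rho(Tt)$ solves it on $[0,1]$ with path $\phi_{Tt}$ and datum $\rho_0^{\mathbf s}$. By Fubini's theorem,
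\[
\int_{[0,1]^{\mathbb N}}\mathbb P\big(T^*\le T\text{ for the datum }T^{-1}\rho_0^{\mathbf s}\big)\,\dd\mathbf s\ \ge\ (1-\varepsilon/2)\,p(T).
\]
So for each $T>0$ there is a deterministic $\mathbf s$ for which this probability is at least $(1-\varepsilon/2)p(T)$.

For the first assertion, decrease $T$ until $p(T)\ge1-\varepsilon/2$. For the second, note that the family $\{\rho_0^{\mathbf s}\}$ is bounded in $C^\infty$. Hence $T^{-1}\rho_0^{\mathbf s}$ lies in the given neighbourhood for all $\mathbf s$ once $T$ is large, and $p(T)>0$ by Lemma \ref{flow}.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Ag} A. Agresti, On the absence of blow-up in the 3D Navier--Stokes equations with transport noise, arXiv:2607.15140.
\bibitem{ABL} A. Agresti, F. Butori, E. Luongo, Global smooth solutions by high mode Lie-transport noise for logarithmically hyperdissipative Navier--Stokes equations, arXiv:2606.28575.
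\bibitem{AB} D. Alonso-Or\'an, A. Bethencourt de Le\'on, On the well-posedness of stochastic Boussinesq equations with transport noise, J. Nonlinear Sci. 30 (2020).
\bibitem{ABT} D. Alonso-Or\'an, A. Bethencourt de Le\'on, S. Takao, The Burgers' equation with stochastic transport: shock formation, local and global existence of smooth solutions, NoDEA 26 (2019).
\bibitem{ABC} L. Alp\"oge, T. Buckmaster, M. P. Coiculescu, Finite-time singularity formation for the three-dimensional Euler equations, arXiv:2611.26772.
\bibitem{BG} M. Bagnara, L. Galeati, Refined uniqueness results for 2D Euler and gSQG with rough Kraichnan noise, arXiv:2601.05982.
\bibitem{BT} A. Bethencourt de Le\'on, S. Takao, Transport noise restores uniqueness and prevents blow-up in geometric transport equations, arXiv preprint (2022).
\bibitem{CM} M. Coghi, M. Maurelli, Existence and uniqueness by Kraichnan noise for 2D Euler equations with unbounded vorticity, arXiv preprint (2023).
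\bibitem{CGO} D. C\'ordoba, F. Gancedo, R. Orive, Analytical behavior of two-dimensional incompressible flow in porous media, J. Math. Phys. 48 (2007).
\bibitem{CMZ} D. C\'ordoba, L. Mart\'inez-Zoroa, Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source, arXiv:2410.22920.
\bibitem{CFH} D. Crisan, F. Flandoli, D. D. Holm, Solution properties of a 3D stochastic Euler fluid equation, J. Nonlinear Sci. 29 (2019).
\bibitem{FaH} B. R. Fabijonas, D. D. Holm, Multi-frequency Craik--Criminale solutions of the Navier--Stokes equations, J. Fluid Mech. 506 (2004).
\bibitem{FGP} F. Flandoli, M. Gubinelli, E. Priola, Well-posedness of the transport equation by stochastic perturbation, Invent. Math. 180 (2010).
\bibitem{FL} F. Flandoli, D. Luo, High mode transport noise improves vorticity blow-up control in 3D Navier--Stokes equations, Probab. Theory Related Fields 180 (2021).
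\bibitem{FH} P. K. Friz, M. Hairer, \emph{A Course on Rough Paths}, 2nd ed., Springer, 2020.
\bibitem{HLP} M. Hofmanov\'a, T. Lange, U. Pappalettera, Global existence and non-uniqueness of 3D Euler equations perturbed by transport noise, Probab. Theory Related Fields 188 (2024).
\bibitem{Holm} D. D. Holm, Variational principles for stochastic fluid dynamics, Proc. R. Soc. A 471 (2015).
\bibitem{JR} S. Jiao, M. Romito, Delayed blow-up in 3D fluids via pseudo-transport noise, arXiv:2605.28194.
\bibitem{JMR} J.-L. Joly, G. M\'etivier, J. Rauch, Coherent and focusing multidimensional nonlinear geometric optics, Ann. Sci. \'Ec. Norm. Sup\'er. 28 (1995).
\bibitem{Ku} H. Kunita, \emph{Stochastic Flows and Stochastic Differential Equations}, Cambridge University Press, 1990.
\bibitem{LH} A. Lifschitz, E. Hameiri, Local stability conditions in fluid dynamics, Phys. Fluids A 3 (1991).
\bibitem{OAI} OpenAI, Finite time blowup for the Euler equation, preprint (2026).
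\bibitem{Zh} F. Zheng, Finite-time blowup of the IPM equation from smooth initial data without forcing, arXiv:2610.06544.
\end{thebibliography}

\end{document}
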